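\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title[Base-change of log canonical families]{Base-change of log canonical families in positive characteristic: multiple fibers and higher-dimensional bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract:} Let $X\to C$ be a one-parameter family in characteristic $p>0$ which is log canonical with respect to its reduced special fiber. We show that a single explicit Frobenius base-change decides whether this property survives all finite base-changes. There is nothing to check along a component of multiplicity prime to $p$, and for Calabi--Yau degenerations one such component suffices to produce a locally stable reduction. We also prove that local stability over a smooth base of any dimension is preserved by arbitrary base-change, and we find the optimal bound for the wild coefficients of Benozzo--Posva. The results are unconditional and hold in all dimensions and for all $p$.
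\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic $p>0$ and a smooth pointed curve $(0\in C)$ over $k$. A family of pairs $(X,\Delta)\to C$ is \emph{locally stable} if $(X,\Delta+X_0)$ is log canonical (lc). Benozzo and Posva \cite{BP} ask whether this property is preserved by finite base-changes $C'\to C$. Building on \cite{HZ,Pos}, they reduce the problem to Frobenius base-changes. They express the resulting discrepancies through \emph{wild coefficients}, which they bound under an $F$-splitting assumption. As explained in \cite[\S7.1]{BP}, a positive answer follows from the literature for threefolds when $p>5$, for local complete intersections, and for $F$-pure families \cite{BMP,IR,PST}.

Local stability forces $X_0$ to be reduced. But the degenerations produced by the Minimal Model Program are only known to make $(X,\Delta+\red X_0)$ lc, and one base-changes in order to remove the multiplicities. This is understood when \emph{all} multiplicities are prime to $p$, since a tame cover then suffices (see \cite{Chu}). Moduli theory also requires bases of higher dimension. We therefore study a broader problem.

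\begin{question}
When is log canonicity of $(X,\Delta+\red X_0)$ preserved by every finite base-change? What happens over bases of arbitrary dimension?
\end{question}

Let $X$ be normal and flat over $C$, with geometrically integral generic fiber, and let $\Delta\geq0$ be horizontal. Given $(0'\in C')\to(0\in C)$, let $X'$ be the normalization of $X\times_CC'$. Define $\Theta'$ by requiring that $K_{X'/C'}+\Theta'-X'_{0'}$ be the pullback of $K_{X/C}+\Delta+\red X_0-X_0$. We call the base-change \emph{admissible at $x\in X_0$} if, at every point above $(x,0')$, the pair $(X',\Theta')$ is lc and the vertical part of $\Theta'$ is $\red X'_{0'}$. A vertical divisor $E$ over $X$ is \emph{tame} if its multiplicity $m_E=\ord_EX_0$ is prime to $p$.

\begin{mainthm}[\S\ref{s:local}]\label{A}
Assume that $(X,\Delta+\red X_0)$ is lc at a closed point $x\in X_0$. Let $E$ be any vertical lc place whose center contains $x$, for instance a component of $X_0$ through $x$. Let $p^a$ be the largest power of $p$ dividing $m_E$. The following are equivalent:
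\begin{enumerate}
\item[(a)] every finite base-change is admissible at $x$;
\item[(b)] the base-change by the $a$-th Frobenius of $C$ is admissible at $x$.
\end{enumerate}
In particular, (a) holds if $E$ is tame. If (a) holds, then $X'\to C'$ is locally stable above $x$ whenever the ramification index at $0'$ is divisible by the multiplicities of the components through $x$.
\end{mainthm}

The exponent $a$ cannot be lowered (Example~\ref{ex:a}). When $X_0$ is reduced and $X\times_CC'$ is normal, as it is for the strongly locally stable families of \cite{BP}, the theorem answers the question of Benozzo and Posva.

For Calabi--Yau fibers one divisor controls the whole degeneration, including the components that it does not meet, and no model is needed. Let $Z$ be a normal, projective, geometrically integral variety over $K=k(C)$, and let $D\geq0$ satisfy $K_Z+D\sim_{\mathbb Q}0$. Write $\mu(C')$ for the infimum, over the divisors above $0'$, of the weight function \cite{MN} of a fixed trivializing form. Its normalization is given in \S\ref{s:families}.

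\begin{mainthm}[\S\ref{s:CY}]\label{B}
Assume that $\mu(C)$ is attained at a divisor $E$, and let $p^a$ be the largest power of $p$ dividing $m_E$. Then $\mu(C')=\mu(C)$ for every finite base-change if and only if this holds for the $a$-th Frobenius.

In particular, let $X\to C$ be projective, with $(X,\Delta+\red X_0)$ lc and $K_X+\Delta+\red X_0\sim_{\mathbb Q}0$. If one component of $X_0$ is tame, then $X'\to C'$ is locally stable along $X'_{0'}$ whenever the ramification index at $0'$ is divisible by all the multiplicities of $X_0$.
\end{mainthm}

Next, let $S$ be a smooth variety and $X$ a normal variety. Let $f\colon X\to S$ be equidimensional, and smooth at the generic points of its fibers. Let $\Delta\geq0$ contain no component of a fiber, with $K_X+\Delta$ $\mathbb Q$-Cartier. For any morphism $T\to S$ from a normal variety there is a normalized pullback $f_T\colon(X_T,\Delta_T)\to T$, see \S\ref{s:families}. We write $A$ for log discrepancies, with $A=0$ at the trivial valuation.

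\begin{mainthm}[\S\ref{s:bases}]\label{C}
The following are equivalent:
\begin{enumerate}
\item[(a)] every closed point $o\in S$ has local parameters $t_1,\dots,t_r$ such that $(X,\Delta+\sum\dv t_i)$ is lc at the points of $f^{-1}(o)$;
\item[(b)] every normalized closed fiber $(X_o,\Delta_o)$ is lc;
\item[(c)] for every $T\to S$, every $B$ with $K_T+B$ $\mathbb Q$-Cartier, and every divisorial valuation $v$ centered on $X_T$,
$$A_{X_T,\Delta_T+f_T^*B}(v)\geq A_{T,B}(v|_{k(T)}).$$
\end{enumerate}
\end{mainthm}

Thus local stability is preserved by all morphisms of smooth bases, flat or not, and the pullback to any lc pair has lc total space. For characteristic $0$, see \cite[Chapter 4]{Kol23}.

We then return to the wild coefficient $\gamma_w(E)$ of a wild (that is, non-tame) vertical divisor. Put $\delta(E)=\gamma_w(E)+1$ if $E$ is $T_{X/C}$-invariant, and $\delta(E)=\gamma_w(E)$ otherwise. The bound of \cite[\S8.3]{BP} grows like $(p-1)\cdot a(E;X,\Delta+X_0)$.

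\begin{mainthm}[\S\ref{s:wild}]\label{D}
Let $(X,\Delta)\to C$ be locally stable, and let $E$ be a wild divisor over $X$. Then
$$\delta(E)\leq\frac p{p-1}\,A_{X,\Delta+X_0}(E).$$
For every $p$, equality occurs with $X$ smooth, $\Delta=0$ and $\delta(E)$ arbitrarily large. If $(X,\Delta)$ is $1$-$F$-split along $(p-1)X_0$, the factor $p/(p-1)$ can be replaced by $1$, which is again optimal.
\end{mainthm}

The extremal examples show that $T_{X/C}$ need not be an lc foliation. This settles a question left open in \cite[\S7.3]{BP}.

The main tool is an inversion of adjunction along arbitrary lc places (Theorem~\ref{t:ioa}). Its local form is the analogue of theorems of Kawakita and Hacon in characteristic $0$ \cite{Kaw,Hac}. The proof runs as follows. A divisor of negative log discrepancy gives a filtration for which a Frobenius trace is contracting. We pass to the graded ring of the lc place, refine the filtration to a valuation, and replace that valuation by a divisorial one. The trace is never required to be surjective, so $F$-purity plays no role.

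Comparing traces with discrepancies and restricting them to lc centers are ideas of \cite{HW,Sch}. Canton \cite{Can} used traces to define log discrepancies of arbitrary valuations. Our use of logarithmic forms follows Temkin's K\"ahler seminorm \cite{Tem}, in whose language $\delta$ is a log different.

\begin{remark}
We do not treat mixed characteristic. When the criteria of Theorems~\ref{A} and~\ref{B} fail, we do not prove that some other model becomes locally stable after base-change.
\end{remark}

Sections~\ref{s:def} and~\ref{s:prelim} set up weights and traces, and Section~\ref{s:fib} computes how weights change under base-change. Inversion of adjunction is proved in Section~\ref{s:ioa} and applied in Section~\ref{s:perm}. Section~\ref{s:wild} contains the proof of Theorem~\ref{D} and the examples.

\section{Definitions}\label{s:def}

\subsection{Notations and conventions}
We use the terminology of \cite{Kol13}. A pair is \emph{lc at $x$} if every divisor whose center contains $x$ has non-negative log discrepancy.

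Let $F/k$ be a function field of transcendence degree $n$. Valuations are real-valued and trivial on $k$. A \emph{divisor over $F$} is a prime divisor $E$ on a normal model, and a \emph{divisorial valuation} is a positive multiple of some $\ord_E$. Divisorial valuations remain divisorial on finite extensions, and their restrictions to subfields are trivial or divisorial.

An \emph{$N$-form} is a non-zero element of $(\Omega^n_{F/k})^{\otimes N}$. The letter $N$ always denotes a positive integer, but forms of negative degree will occur. For $z\in(F^\times)^n$ put $\dlog z=\bigwedge_idz_i/z_i$. We call $z$ a \emph{log basis} at $E$ if the $dz_i/z_i$ form a basis of $\Omega^1(\log E)$ at the generic point of $E$. A \emph{standard} log basis consists of a uniformizer $\pi=z_1$ and lifts of a $p$-basis of $k(E)$.

For a multiple $v$ of $\ord_E$ and a log basis $z$, the \emph{weight} of the form $\sigma=g(\dlog z)^m$ is $\wt_v\sigma=v(g)$. If $\sigma$ is an $N$-form with $\dv\sigma=-N\Delta$ on $X$, then
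$$\wt_v\sigma=N\cdot A_{X,\Delta}(v)$$
for $v$ centered on $X$. So $\Delta\geq0$ means that $\sigma$ has no zeros. If $\wt_E\sigma=0$ and $z$ is standard, the \emph{residue} of $\sigma$ is the form $\sigma_E=\bar g\,(\dlog(\bar z_2,\dots,\bar z_n))^N$ on $k(E)$. We ignore non-zero constant factors in forms.

We write $\gr_EF=k(E)[\varpi^{\pm1}]$. If $\ord_Ef=m$, the \emph{initial form} of $f$ is $\ini f=(f/\pi^m)|_E\,\varpi^m$. A tuple is a log basis exactly when its initial forms are a $p$-basis of $k(E)(\varpi)$.

\subsection{Families and their pullbacks}\label{s:families}
Our families have relative dimension $d\geq1$. Let $t$ and $t'$ be uniformizers at $0$ and $0'$; we shrink the curves around these points freely. A divisor is \emph{vertical} if $\ord_Et>0$. Every $N$-form on $F=k(X)$ can be written
$$\sigma=s\wedge(\dlog t)^N,\qquad s\in(\Omega^d_{F/K})^{\otimes N}.$$
Its \emph{base-change} is the form $\sigma'=s\wedge(\dlog t')^N$ on $F'=F\otimes_Kk(C')$. If $\dv\sigma=-N(\Delta+\red X_0)$ locally on $X$, then $\dv\sigma'=-N\Theta'$.

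In Theorem~\ref{B} we fix $s$ with $\dv s=-ND$ on $Z$, and set
$$\mu(C')=\inf_{E'\text{ vertical}}\frac{\wt_{E'}\sigma'}{N\ord_{E'}t}.$$

In Theorem~\ref{C}, let $U$ be the smooth locus of $f$. We define $X_T$ as the normalization of the closure of $U_T$ in $X\times_ST$; it may be disconnected. Locally on $X$, choose a relative $N$-form $s$ with $\dv s=-N\Delta$ as a section of $NK_{X/S}$. It pulls back along $U_T\to U$ to a relative form $s_T$, and we put $\Delta_T=-\frac1N\dv s_T$. The fibers of $f_T$ have pure dimension $d$, and $U_T$ is dense in each of them.

\section{Preliminary observations}\label{s:prelim}

\subsection{Weights and residues}
\begin{lemma}\label{l:pull}
Let $F\subset F'$ be function fields and let $\sigma$ be an $N$-form on $F$. Suppose that $\sigma'=\sigma\wedge(\dlog y)^N$ is an $N$-form on $F'$, for some (possibly empty) tuple $y$. Then $\wt_v\sigma'\geq\wt_{v|_F}\sigma$ for every divisorial $v$, where the right-hand side is $0$ if $v|_F$ is trivial.
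\end{lemma}
\begin{proof}
Write $\sigma=g(\dlog z)^N$ with $v(g)=\wt_{v|_F}\sigma$. The form $\dlog z\wedge\dlog y$ has at worst logarithmic poles, so its weight is non-negative.
\end{proof}

\begin{lemma}\label{l:two}
Let $\sigma$ be an $N$-form on $k(X)$, let $E$ be a divisor over $X$, and let $u$ be a divisor over $k(E)$ with center $x\in X$. There are an integer $\beta$ and divisorial valuations $v_l$ $(l\geq1)$ centered at $x$ such that:
\begin{enumerate}
\item[(a)] $\wt_{v_l}\sigma=l\wt_E\sigma+\beta$, and $\beta=\wt_u\sigma_E$ if $\wt_E\sigma=0$;
\item[(b)] $v_1(f)\leq\lambda(\ini f)$ for $0\neq f\in\mathcal O_{X,x}$, where $\lambda\colon(\gr_EF)^\times\to\mathbb Z$ is a homomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a model over $X$ on which $E$ is a divisor and the center of $u$ has codimension two. By resolution of two-dimensional excellent schemes, we may assume that the local ring at this center is regular, with parameters $\pi,\pi_2$, that $E=V(\pi)$, and that $\dv\sigma$ is supported on $V(\pi\pi_2)$. Let $v_l$ be the monomial valuation with weights $(l,1)$, and let $\beta$ be the weight of $\sigma$ along $V(\pi_2)$. Then (a) is clear. If $f=\pi^mf_1$ with $f_1|_E\neq0$, then $v_1(f)\leq m+\ord_u(f_1|_E)$, which gives (b).
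\end{proof}

Taking $l\gg0$, we see that \emph{log canonicity at a closed point $x$ can be tested on the divisors whose center equals $x$}.

\begin{lemma}\label{l:eff}
The divisor $\Delta_T$ and the horizontal part of $\Theta'$ are effective.
\end{lemma}
\begin{proof}
Let $\eta$ be an $N$-form without zeros on a normal variety $V$. Let $W$ be a component of $V(g_1,\dots,g_r)$. Assume that, at the generic point of $W$, the $g_i$ are regular parameters and $\eta$ is a generator. Then the iterated residue of $\eta/(g_1\cdots g_r)^N$ has no zeros on the normalization of $W$. For $r=1$ this is the effectivity of the different \cite[Proposition 4.5]{Kol13}, and the general case follows by induction.

Divisors of $X_T$ meet the preimage of the smooth locus of $T$, so we may assume that $T$ is smooth. Apply the above to $V=X\times T$ and to local equations of the graph of $T\to S$. The same argument over $C\setminus\{0\}$ applies to $\Theta'$.
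\end{proof}

\subsection{Frobenius traces}
Let $q=p^e$ and let $z$ be a $p$-basis of $F$. Every $f\in F$ has a unique expansion $f=\sum_Jf_J^qz^J$, with $J\in\{0,\dots,q-1\}^n$. The iterated Cartier operator sends $f\dlog z$ to $f_0\dlog z$. Hence a $(1-q)$-form $\rho=r(\dlog z)^{1-q}$ defines a map
$$T_\rho(f)=(rf)_0$$
which does not depend on $z$. It is additive and satisfies $T_\rho(g^qf)=gT_\rho(f)$; we call such maps \emph{$q^{-1}$-linear}.

If $z$ is a standard log basis at $v$, then $v(f)=\min_Jv(f_J^qz^J)$. Therefore
\begin{equation}\label{e:trace}
v(T_\rho f)\geq\frac{v(f)+\wt_v\rho}q.
\end{equation}
Applied to prime divisors, this shows that $T_\rho$ preserves the regular functions on a normal variety on which $\rho$ is regular.

If $\rho$ is a generator on a smooth affine variety $\Spec B$, then $B$ has no non-zero proper $T_\rho$-stable ideal. Indeed, every $q^{-j}$-linear endomorphism of $B$ has the form $T_\rho^j(b\,\cdot\,)$, and for $j\gg0$ a given non-zero element is locally part of a basis of $B$ over $B^{q^j}$.

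\section{Fibrations and weights}\label{s:fib}
Let $E$ be a vertical divisor and write $t=u\pi^m$, with $u$ a unit and $m=m_E$. We define $\delta(E)\geq0$ as the order of vanishing of $dt/t$ in $\Omega^1(\log E)$. If $E$ is tame then $\delta(E)=0$.

If $E$ is wild, then by definition $du=\pi^{\gamma_w(E)}\eta$, where $\eta$ is regular and not divisible by $\pi$. Its order in $\Omega^1(\log E)$ is $1$ if $\eta$ is proportional to $d\pi$ modulo $\pi$, and $0$ otherwise. The first case is the $T_{X/C}$-invariant one \cite[\S7.3.2]{BP}. So this definition of $\delta$ agrees with the one in the introduction.

The next lemma is the discrepancy formula of \cite[\S7.3]{BP}, in a form that needs no assumption on the fibers.

\begin{lemma}\label{l:frob}
Let $t'=t^{1/p}$, and let $v'$ be the extension of $\ord_E$ to $F'=F(t')$. Then
$$\wt_{v'}\sigma'=\wt_E\sigma-N(1-1/p)\,\delta(E).$$
There is $b\in F$ with $\ord_E(t-b^p)=m+\delta(E)$. If $E$ is wild and $\delta(E)=0$, the divisor above $E$ has multiplicity $m/p$.
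\end{lemma}
\begin{proof}
For any $b\in F$, the order of $t-b^p$ is at most the order $m+\delta(E)$ of its differential in $\Omega^1(\log E)$. Choose $b$ making it maximal, and put $y=t'-b$. Then $\ini(y^p)$ is not a $p$-th power in $\gr_EF$. So $y^p$ belongs to a log basis $(y^p,z_1,\dots,z_d)$ at $E$, and $\ord_E(y^p)=m+\delta(E)$. The graded field of $v'$ is the degree $p$ extension $(\gr_EF)[\ini y]$, so $(y,z)$ is a log basis at $v'$.

In $\Omega^1_{F'}$, the element $db$ lies in the span of the $dz_i$. Thus
$$\dlog z\wedge\dlog t=\frac{y^p}t\,\dlog z\wedge\dlog(y^p),\qquad
\dlog z\wedge\dlog t'=\frac y{t'}\,\dlog z\wedge\dlog y,$$
on $F$ and $F'$ respectively. These forms have weights $\delta(E)$ and $\delta(E)/p$. Writing $s=g(\dlog z)^N$ gives the formula. In the last case $v'(y)=m/p$ is an integer, so the value group is unchanged.
\end{proof}

\begin{lemma}\label{l:smooth}
Assume that $\delta(E)=0$. Let $C'\to C$ be any finite base-change, with ramification index $e$, and let $E'$ be a vertical divisor above $E$.
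\begin{enumerate}
\item[(a)] If $\wt_E\sigma=0$, then $\wt_{E'}\sigma'=0$. If moreover $E$ is tame, then $k(E')/k(E)$ is separable and $\sigma'_{E'}$ is the pullback of $\sigma_E$.
\item[(b)] If $m$ divides $e$, then $E'$ has multiplicity one.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Complete $t$ to a log basis $(t,z)$ at $E$. The morphism to $(C,0)$ is log smooth near the generic point of $E$ \cite[\S3]{Kat89}. Its fine saturated base-change to $(C',0')$ is log smooth, hence normal \cite{Kat94}, and so it is the normalized base-change. Relative log differentials commute with this base-change. Therefore $(t',z)$ is a log basis at $E'$, which proves the first claim. If $E$ is tame, the $z_i$ can be chosen to be units. Their residues are then a $p$-basis of both $k(E)$ and $k(E')$, which proves the second claim.

(b) Write $t=ct'^e$ with $c$ a unit, and let $y=t'^{e/m}/\pi$. Then $y^m=u/c$. Let $O'\subset F'$ be the ring generated by $y$, by $\mathcal O_{C',0'}$ and by the valuation ring of $E$. Since $y$ is a unit of $O'$, we have $\pi\in t'O'$. So $O'/t'O'$ is a quotient of $k(E)[y]/(y^m-\bar u/\bar c)$. This algebra is a product of fields, because either $p\nmid m$ or $\bar u\notin k(E)^p$. Hence the localization of $O'$ at the center of $E'$ is a DVR with uniformizer $t'$.
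\end{proof}

\section{Inversion of adjunction along lc places}\label{s:ioa}

\subsection{From filtrations to valuations}
A \emph{filtration} on a $k$-algebra $G$ is a function $\nu\colon G\to\mathbb R\cup\{\infty\}$ with $\nu(0)=\infty$, $\nu(k^\times)=0$, and
$$\nu(\xi+\eta)\geq\min\{\nu(\xi),\nu(\eta)\},\qquad\nu(\xi\eta)\geq\nu(\xi)+\nu(\eta).$$
It is a \emph{semivaluation} if the last inequality is always an equality.

We use two standard operations \cite[\S1.3.2]{BGR}. First, $\bar\nu(\xi)=\lim_j\nu(\xi^j)/j$ is a filtration with $\bar\nu\geq\nu$. It is \emph{power-multiplicative}, meaning that $\bar\nu(\xi^j)=j\bar\nu(\xi)$. Second, if $\nu$ is power-multiplicative and $\nu(g)<\infty$, then
$$\nu_g(\xi)=\lim_j\big(\nu(g^j\xi)-j\nu(g)\big)$$
is a power-multiplicative filtration with $\nu_g\geq\nu$ and $\nu_g(g\xi)=\nu(g)+\nu_g(\xi)$.

\begin{lemma}\label{l:shilov}
Let $T\colon G\to G$ be $q^{-1}$-linear, let $c\in\mathbb R$, and let $\nu$ be a filtration such that
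\begin{equation}\label{e:bdd}
\nu(T\xi)\geq\nu(\xi)/q+c\quad\text{for all }\xi.
\end{equation}
If $\gamma=\bar\nu(h)<\infty$ for some $h\in G$, there is a semivaluation $w\geq\nu$ which satisfies \eqref{e:bdd} and $w(h)=\gamma$.
\end{lemma}
\begin{proof}
We first show that $\bar\nu$ satisfies \eqref{e:bdd}. Let $\eta=T\xi$ and $a(i,j)=\nu(\xi^i\eta^j)$. For $\zeta=\xi^i\eta^j$ we have $\zeta\eta=T(\zeta^{q-1}\cdot\zeta\xi)$. Hence
$$a(i,j+1)\geq(1-1/q)\,a(i,j)+a(i+1,j)/q+c.$$
For any real $\alpha<\bar\nu(\xi)$ there is $M$ with $a(i,0)\geq i\alpha-M$ for all $i\geq0$. By induction on $j$,
$$a(i,j)\geq i\alpha+j(\alpha/q+c)-M.$$
Taking $i=0$ gives $\bar\nu(\eta)\geq\alpha/q+c$, as required.

The operation $\nu\mapsto\nu_g$ also preserves \eqref{e:bdd}, since $g^jT\xi=T(g^{qj}\xi)$. Consider the power-multiplicative filtrations $w\geq\nu$ which satisfy \eqref{e:bdd} and $w(h\xi)=\gamma+w(\xi)$ for all $\xi$. This set contains $(\bar\nu)_h$. It is stable under $w\mapsto w_g$ and under suprema of chains. A maximal element $w$ satisfies $w_g=w$ whenever $w(g)<\infty$, so it is a semivaluation.
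\end{proof}

\subsection{From valuations to divisors}
The following lemma is our substitute for resolution of singularities. Step 2 is the finiteness argument familiar from Christol's theorem \cite{Chr}.

\begin{lemma}\label{l:approx}
Let $w$ be a valuation of a function field $L$ which satisfies \eqref{e:bdd} for some non-zero $q^{-1}$-linear map $T\colon L\to L$. Let $\sigma$ be an $N$-form and let $\beta>0$. Assume that
$$w\big(\sigma/(\dlog y)^N\big)\leq-\beta\quad\text{for every $p$-basis $y$ of $L$}.$$
Given finitely many $b_i\in L$ with $w(b_i)>0$, there is a divisorial valuation $u$ with $\wt_u\sigma<0$ and $u(b_i)>0$ for all $i$.
\end{lemma}
\begin{proof}
Let $n$ be the transcendence degree of $L$, and put $\kappa=1/(4Nn)$.

\medskip\textsc{Step 1: an almost orthogonal $p$-basis.}
Every $L^q$-linear functional on $L$ has the form $f\mapsto T(af)^q$. So for every $L^q$-linear endomorphism $D$ of $L$, the numbers $w(Df)-w(f)$ are bounded below.

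Choose a tower $L^p=L_0\subset\dots\subset L_n=L$ of degree $p$ extensions, and let $\epsilon>0$. Let $\partial$ be a non-zero derivation of $L_i$ over $L_{i-1}$. Then $\inf_fw(\partial f/f)$ is finite, and we pick $y_i\in L_i$ which realizes it up to $\epsilon$. The derivation $D=(y_i/\partial y_i)\partial$ satisfies $w(Df)\geq w(f)-\epsilon$. The projection of $L_i$ onto $L_{i-1}y_i^j$ is $1-(D-j)^{p-1}$, so it lowers $w$ by at most $(p-1)\epsilon$.

Take $\epsilon$ with $n(p-1)\epsilon\leq\kappa\beta$, and write $\sigma=g^{-1}(\dlog y)^N$. Then $w(g)\geq\beta$. For the expansion $f=\sum_Jf_J^py^J$ we obtain
\begin{equation}\label{e:orth}
w(f_J^py^J)\geq w(f)-\kappa\,w(g).
\end{equation}

\medskip\textsc{Step 2: reduction to finitely many inequalities.}
On a normal projective model of $L$, choose an effective divisor $H$ with $H\geq\dv y^J$ for all $J\in\{0,\dots,p-1\}^n$. Consider the finite-dimensional $k$-vector space
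$$V=\{f\in L:\dv(f\dlog y)+H\geq0\}\cup\{0\}.$$
Enlarging $H$, we may assume that $V$ contains $g$, the $b_i$, and generators of the field $L$.

The form $f_J\dlog y$ is the image of $y^{-J}f\dlog y$ under the Cartier operator. So if $f\in V$ and $P$ is a prime divisor with coefficient $h$ in $H$, then
$$\ord_P(f_J\dlog y)+1\geq(1-2h)/p>-h.$$
Hence $V$ is stable under the maps $f\mapsto f_J$.

Choose a basis $(e_j)$ of $V$ compatible with the filtration by $w$. Then $w(f)$ is the minimum of $w(e_j)$ over the $e_j$ that occur in $f$. We have $w(g)>0$, and:
\begin{itemize}
\item $w(e_j^py^J)\geq w(e_i)-\kappa\,w(g)$ if $e_j$ occurs in $(e_i)_J$, by \eqref{e:orth};
\item $w(e_j)>0$ if $e_j$ occurs in some $b_i$;
\item $w(e_j)\geq w(g)$ if $e_j$ occurs in $g$.
\end{itemize}
As $\kappa$ is rational, these conditions say that finitely many elements lie in the valuation ring of $w$ or in its maximal ideal. Take an affine model of $L$ on which $w$ has a center and these elements are regular. Any divisorial valuation $w'$ with the same center satisfies the same conditions.

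Fix such a $w'$ and put $\varepsilon=\kappa\,w'(g)$. For $f\in V$, let $\ell(f)\leq w'(f)$ be the minimum of $w'(e_j)$ over the $e_j$ that occur in $f$. Then $p\,\ell(f_J)+w'(y^J)\geq\ell(f)-\varepsilon$. Iterating, for every power $Q$ of $p$ the expansion $f=\sum_Jf_J^Qy^J$ satisfies
\begin{equation}\label{e:iter}
w'(f_J^Qy^J)\geq\ell(f)-\frac{Q-1}{p-1}\,\varepsilon\qquad(f\in V).
\end{equation}

\medskip\textsc{Step 3: Taylor expansion.}
As $L/k(y)$ is finite and separable, there is a unique $k$-homomorphism $\Phi\colon L\to L[[U_1,\dots,U_n]]$ which is the identity modulo $(U)$ and sends $y_i$ to $y_i(1+U_i)$. If all entries of a multi-index $I$ are smaller than $Q$, the coefficient of $U^I$ in $\Phi(f)$ is $\sum_J\binom JIf_J^Qy^J$. The least such $Q$ satisfies $(Q-1)/(p-1)\leq2|I|$. So for $f\in V$, this coefficient has $w'$-value at least $\ell(f)-2\varepsilon|I|$, by \eqref{e:iter}.

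Consider the ring of series $\sum a_IU^I$ with $w'(a_I)+3\varepsilon|I|\to\infty$. It carries the Gauss valuation $\widetilde w=\min_I(w'(a_I)+3\varepsilon|I|)$, and it contains $\Phi(k[V])$. Thus $u=\widetilde w\circ\Phi$ extends to a valuation of $L$, and $u\geq\ell$ on $V$. In particular $u(b_i)>0$ and $u(g)\geq w'(g)>0$.

The valuation $\widetilde w$ is divisorial on $L(U)$. Since $\Phi(L)$ is finite over $k(\Phi(y))\subset L(U)$, it is also divisorial on the compositum $L(U)\cdot\Phi(L)$. Hence its non-trivial restriction $u$ is divisorial.

Finally, $\Phi(y_i\partial_{y_i}f)=(1+U_i)\partial_{U_i}\Phi(f)$. So $u(y_i\partial_{y_i}f/f)\geq-3\varepsilon$ for non-zero $f\in k[V]$, and therefore for all $f\in L^\times$. If $z$ is a log basis at $u$, taking a determinant gives $u(\dlog z/\dlog y)\geq-3n\varepsilon$. We conclude that
$$\wt_u\sigma\leq-u(g)+3Nn\varepsilon\leq-w'(g)/4<0.\qedhere$$
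\end{proof}

\subsection{The main statement}
In the next theorem, $E$ and $v$ need not have centers on $\Spec O$.

\begin{theorem}\label{t:ioa}
Let $O$ be a normal finitely generated $k$-domain with fraction field $F$, and let $\sigma$ be an $N$-form without zeros on $\Spec O$. Let $E$ be a divisor over $F$ with $\wt_E\sigma=0$, and let $v$ be a divisorial valuation with $\wt_v\sigma<0$. Take initial forms along $E$, and assume:
\begin{itemize}
\item[(I)] for each $0\neq h\in O$ there is a constant $c_h$ such that $v(f)\leq c_hj$ whenever $f\in O$, $j\geq1$ and $\ini f=(\ini h)^j$.
\end{itemize}
Let $b_i\in O$ be finitely many elements with $\ord_Eb_i=0$ and $v(b_i)>0$. Then there is a divisorial valuation $u$ of $k(E)$ with $\wt_u\sigma_E<0$ and $u(\bar b_i)>0$ for all $i$.
\end{theorem}
\begin{proof}
\textsc{Step 1: the graded ring.}
Let $G\subset\gr_EF$ be spanned by the initial forms of the elements of $O$. It is a graded domain, not necessarily Noetherian, with fraction field $L=k(E)(\varpi)$. For homogeneous $\xi\neq0$ put
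$$\nu(\xi)=\sup\{v(f):f\in O,\ \ini f=\xi\}.$$
Extend $\nu$ to $G$ by taking the minimum over homogeneous components. By (I), $\nu(1)$ is finite, and hence zero. So $\nu$ is a filtration. Again by (I), $\bar\nu$ is finite on non-zero homogeneous elements.

Fix a standard log basis $z$ at $E$. Define the initial form of $g(\dlog z)^m$ to be the form $(\ini g)(\dlog\ini z)^m$ on $L$. Then $\ini\sigma=\sigma_E\wedge(\dlog\varpi)^N$.

Choose a form $\theta$ of degree one with $h_0=\theta^N/\sigma\in O$. Choose a finitely generated graded subring $B\subset G$ with fraction field $L$. Since $\ini\theta$ and $\ini\sigma$ are homogeneous, there is a homogeneous $0\neq h\in B$ such that $B[1/h]$ is smooth and both forms are generators there. In particular $\ini h_0$ is a unit of $B[1/h]$, so $(\ini h_0)\,\xi_0=h^l$ for some $\xi_0\in B$ and $l\geq0$. Put $\gamma=\bar\nu(h)$.

\medskip\textsc{Step 2: the trace.}
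Let $q$ be a power of $p$, and write $jN=q-1+i$ with $0\leq i<N$. The $(1-q)$-form $\rho=\theta^i\sigma^{-j}$ satisfies
\begin{equation}\label{e:rho}
\rho^N=h_0^i\,\sigma^{1-q}.
\end{equation}
It is therefore regular on $\Spec O$, and $T_\rho(O)\subset O$.

Let $T=T_{\ini\rho}\colon L\to L$. Comparing expansions in the $p$-bases $z$ and $\ini z$, we see that $T(\ini f)$ is either $0$ or $\ini(T_\rho f)$. Hence $T(G)\subset G$. By \eqref{e:trace}, the filtration $\nu$ satisfies \eqref{e:bdd} with $c=\wt_v(\rho)/q$.

Lemma~\ref{l:shilov} gives a semivaluation $w\geq\nu$ which satisfies \eqref{e:bdd} and $w(h)=\gamma$. It extends to $G[1/h]$, where it still satisfies \eqref{e:bdd}. The elements of $B[1/h]$ of infinite value form a proper $T$-stable ideal, which must be zero. As $G\subset\Frac B$, it follows that $w$ extends to a valuation of $L$. It satisfies \eqref{e:bdd} on $L$, by $q^{-1}$-linearity.

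\medskip\textsc{Step 3: conclusion.}
Let $y$ be any $p$-basis of $L$, and write $\ini\rho=r(\dlog y)^{1-q}$. Then $T(1/r)=1$, so \eqref{e:bdd} gives $w(r)\geq\wt_v\rho$. Using \eqref{e:rho}, this becomes
$$w\big(\ini\sigma/(\dlog y)^N\big)\leq\wt_v\sigma+\frac{i\,\big(w(\ini h_0)-v(h_0)\big)}{q-1}.$$
Now $w(\ini h_0)\leq l\gamma-\nu(\xi_0)$, and this bound does not depend on $q$. So we can choose $q$ such that the right-hand side is negative; it does not depend on $y$. Also $w(\bar b_i)\geq v(b_i)>0$.

By Lemma~\ref{l:approx}, some divisorial valuation of $L$ is positive on the $\bar b_i$ and gives negative weight to $\ini\sigma$. By Lemma~\ref{l:pull}, its restriction to $k(E)$ has the required properties.
\end{proof}

We verify condition (I) in a local and in a global situation.

\begin{corollary}\label{c:loc}
Let $X$ be normal, and let $\dv\sigma=-N\Theta$ with $\Theta\geq0$. Let $E$ be a divisor with $\wt_E\sigma=0$ whose center contains the closed point $x$. Then $(X,\Theta)$ is lc at $x$ if and only if $\wt_u\sigma_E\geq0$ for every divisor $u$ over $k(E)$ centered at $x$.
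\end{corollary}
\begin{proof}
The condition is necessary by Lemma~\ref{l:two}(a). Conversely, let $X=\Spec O$, and suppose that some $v$ centered at $x$ has negative weight.

Izumi's theorem \cite{Ree} states that any two divisorial valuations centered at a normal point are bounded by multiples of each other on its local ring. If the center of $E$ is $x$, compare $v$ with $\ord_E$. Otherwise choose a divisor over $k(E)$ centered at $x$, and compare $v$ with the valuation $v_1$ of Lemma~\ref{l:two}(b). In both cases (I) follows.

Choose generators of the $k$-algebra $O$ which vanish at $x$, and let the $b_i$ be those of order zero along $E$. Theorem~\ref{t:ioa} gives a divisor $u$ centered at $x$ with $\wt_u\sigma_E<0$.
\end{proof}

\begin{corollary}\label{c:glob}
Let $Z$ be normal, projective and geometrically integral over $K$. Let $s$ be a relative $N$-form without zeros on $Z$, and put $\sigma=s\wedge(\dlog t)^N$. Let $E$ be a vertical divisor with $\wt_E\sigma=0$, such that $\sigma_E$ has non-negative weight at every divisor over $k(E)$. Then $\sigma$ has non-negative weight at every vertical divisor.
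\end{corollary}
\begin{proof}
Suppose that a vertical divisor $E_1$ has negative weight. Choose a normal projective model $Y\to C$ of $Z$ on which $E$ and $E_1$ appear, and a very ample divisor $H$ on $Y$. We claim that there is a constant $c$ with
\begin{equation}\label{e:zar}
\frac{\ord_{E_1}f}{m_{E_1}}\leq\frac{\ord_Ef}{m_E}+cm\qquad\text{for all }m\geq0,\ 0\neq f\in H^0(Z,mH)\subset F.
\end{equation}
To see this, extend $k$ and intersect $Y$ with $d-1$ generic hyperplanes. This does not change the orders of functions defined over $k$ along the components of the special fiber. After resolving, we may thus assume that $Y$ is a smooth surface with connected fibers.

Let $V$ be the part of $\dv f+mH$ supported on $Y_0$. The horizontal part is effective, so $V\cdot\Gamma\leq mH\cdot\Gamma$ for each component $\Gamma$ of $Y_0$. Since $V\cdot Y_0=0$, all the $|V\cdot\Gamma|$ are $O(m)$. By Zariski's lemma, $V$ differs from a multiple of $Y_0$ by $O(m)$. This proves \eqref{e:zar}.

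Return to the original $Y$. Shrink $C$ so that it is affine and $\sigma$ has no zeros on $Y\setminus Y_0$. Put
$$O=\bigoplus_{m\geq0}H^0(Y\setminus Y_0,mH)\,\tau^m\subset F(\tau).$$
Outside a subset of codimension at least two, $\Spec O$ is a $\mathbb G_m$-torsor over $Y\setminus Y_0$. So $\sigma\wedge(\dlog\tau)^N$ has no zeros on it. Extend $E$ and $E_1$ to $F(\tau)$ as Gauss valuations with $\tau$ of value $0$. The weights are unchanged, and the residue becomes $\sigma_E\wedge(\dlog\tau)^N$.

If $f=\sum f_m\tau^m$ satisfies $\ini f=(\ini h)^j$, then $\ord_Ef_m=j\ord_Eh$ for some $m\leq j\deg h$. Since $\ord_{E_1}f\leq\ord_{E_1}f_m$, condition (I) follows from \eqref{e:zar}. Theorem~\ref{t:ioa} and Lemma~\ref{l:pull} now give a divisor over $k(E)$ at which $\sigma_E$ has negative weight. This is a contradiction.
\end{proof}

\section{Permanence under base-change}\label{s:perm}

\subsection{Families with multiple fibers}\label{s:local}
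\begin{proof}[Proof of Theorem~\ref{A}]
Shrink $X$ so that $\dv\sigma=-N(\Delta+\red X_0)$ for an $N$-form $\s\s\s\sigma$. Clearly (a) implies (b). We prove the converse.

\medskip\textsc{Case 1: $E$ is tame.}
Let $x'\in X'$ lie above $(x,0')$. We claim that $(X',\Theta')$ is lc at $x'$ as soon as $\Theta'$ is effective near $x'$.

There is a divisor $E'$ above $E$ whose center contains $x'$. Indeed, as $X$ is normal, the automorphisms of a normal closure of $F'/F$ permute the points above $x$ transitively. By Lemma~\ref{l:smooth}, we have $\wt_{E'}\sigma'=0$, and $\sigma'_{E'}$ is the pullback of $\sigma_E$. By Corollary~\ref{c:loc}, the form $\sigma_E$ has non-negative weight at the divisors centered at $x$. By Lemma~\ref{l:pull}, the same holds for $\sigma'_{E'}$ and $x'$. The claim follows from Corollary~\ref{c:loc}, applied to $X'$.

Consider first the Frobenius base-change. The horizontal part of $\Theta'$ is effective by Lemma~\ref{l:eff}, and its vertical coefficients are at least $1$ by Lemma~\ref{l:frob}. So the claim applies. Lemma~\ref{l:frob} then gives
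\begin{equation}\label{e:wild}
(1-1/p)\,\delta(P)\leq A_{X,\Delta+\red X_0}(P)
\end{equation}
for every vertical divisor $P$ whose center contains $x$. In particular, $\delta$ vanishes on all components of $X_0$ through $x$.

Now take an arbitrary base-change. By Lemma~\ref{l:smooth}, the vertical part of $\Theta'$ near $x'$ is $\red X'_{0'}$. So $\Theta'$ is effective there, and the claim shows that the base-change is admissible.

\medskip\textsc{Case 2: $a\geq1$.}
Let $E^{(i)}$ be the divisor above $E$ on the $i$-th normalized Frobenius base-change $X^{(i)}$. By Lemma~\ref{l:frob}, the weights of the successive extensions of $\ord_E$ do not increase. They start at $0$, and by (b) the $a$-th one is non-negative. Hence $\delta(E^{(i)})=0$ for $i<a$, and each step divides the multiplicity by $p$. So $E^{(a)}$ is a tame lc place. The same argument shows that $\delta$ vanishes on the components through $x$.

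By Case 1, every base-change of $X^{(a)}$ is admissible above $x$. Given $C'\to C$, its $a$-th Frobenius cover dominates that of $C$. So the $a$-th Frobenius base-change of $\sigma'$ has non-negative weights above $x'$. By Lemma~\ref{l:frob}, the form $\sigma'$ has non-negative weight at every divisor with center $x'$. Thus $(X',\Theta')$ is lc at $x'$. The vertical part of $\Theta'$ is $\red X'_{0'}$ near $x'$, by Lemma~\ref{l:smooth}(a).

In both cases $\delta$ vanishes on the components through $x$. So the last assertion of the theorem follows from Lemma~\ref{l:smooth}(b).
\end{proof}

\subsection{Calabi--Yau degenerations}\label{s:CY}
\begin{proof}[Proof of Theorem~\ref{B}]
Replacing $s$ by a suitable $t^is^j$ shifts all the $\mu(C')$ by the same constant. So we may assume that $\wt_E\sigma=0=\mu(C)$.

Suppose that $E$ is tame. By Lemma~\ref{l:two}, applied to a proper model, $\sigma_E$ has non-negative weight at every divisor over $k(E)$. Let $E'$ be a vertical divisor above $E$. By Lemmas~\ref{l:smooth} and~\ref{l:pull}, we have $\wt_{E'}\sigma'=0$, and $\sigma'_{E'}$ has non-negative weights. The form $s$ has no zeros on the normalization of $Z_{k(C')}$, by Lemma~\ref{l:eff}. So Corollary~\ref{c:glob} gives $\mu(C')=0$.

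Now let $a\geq1$, and assume that $\mu$ vanishes for the $a$-th Frobenius. As in Case 2 above, $\delta(E)=0$, and $E^{(a)}$ is a tame divisor of weight zero. By the tame case, $\mu$ vanishes on the $a$-th Frobenius cover of any $C'$. Then $\mu(C')\geq0$ by Lemma~\ref{l:frob}, and $\mu(C')\leq0$ by Lemma~\ref{l:smooth}.

In the last assertion, take $\sigma$ with $\dv\sigma=-N(\Delta+\red X_0)$. Every component of $X_0$ computes $\mu(C)=0$, and one of them is tame. So $\mu(C')=0$ for all $C'$, and $(X',\Theta')$ is lc along $X'_{0'}$. The Frobenius case and Lemma~\ref{l:frob} show that $\delta$ vanishes on all components of $X_0$. We conclude by Lemma~\ref{l:smooth}.
\end{proof}

\subsection{Bases of arbitrary dimension}\label{s:bases}
\begin{proof}[Proof of Theorem~\ref{C}]
We work locally on $X$, with $s$ as in \S\ref{s:families}.

Let $T\to S$ be a morphism from a smooth variety of dimension $j\geq1$. Let $o'\in T$ be a closed point above $o\in S$, with local parameters $t=(t_1,\dots,t_j)$. Near the fiber over $o'$, the form $\sigma=s_T\wedge(\dlog t)^N$ has divisor $-N(\Delta_T+\sum\dv t_i)$. This boundary is effective by Lemma~\ref{l:eff}.

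Let $W$ be a component of this fiber. It is finite and birational over a component of $f^{-1}(o)$. Let $E$ be the divisor obtained by blowing up the generic point of $W$. Then $\wt_E\sigma=0$, and
$$k(E)=k(W)(y),\qquad\sigma_E=s_o\wedge(\dlog y)^N,\qquad y=(t_2/t_1,\dots,t_j/t_1).$$
By Lemma~\ref{l:pull}, the weight of $\sigma_E$ at a divisorial valuation of $k(E)$ is at least the weight of $s_o$ at its restriction to $k(W)$. Equality holds for Gauss extensions. So Corollary~\ref{c:loc} shows:
\begin{equation}\label{e:equiv}
\Big(X_T,\Delta_T+\sum\dv t_i\Big)\text{ is lc along }f_T^{-1}(o')\iff(X_o,\Delta_o)\text{ is lc}.
\end{equation}
Taking $T=S$ proves that (a) and (b) are equivalent. Clearly (c) implies (a).

Assume (b), and let $T,B,v$ be as in (c); we may suppose that $\dim T\geq1$. Locally choose an $N$-form $\rho$ on $T$ with divisor $-NB$, enlarging $N$ if necessary. We must show that $\wt_v(s_T\wedge\rho)\geq\wt_{v|_{k(T)}}\rho$.

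If $v|_{k(T)}$ is a multiple of $\ord_P$, replace $T$ by a smooth model over it on which $P$ is a smooth divisor. If $v|_{k(T)}$ is trivial, replace $T$ by its smooth locus. In both cases $v$ still has a center on $X_T$. Choose a closed point of this center, with image $o'\in T$. Choose parameters $t$ at $o'$, with $P=V(t_1)$ in the first case. Then $\rho=g(\dlog t)^N$ with $v(g)=\wt_{v|_{k(T)}}\rho$. By \eqref{e:equiv},
$$\wt_v(s_T\wedge\rho)=v(g)+\wt_v\big(s_T\wedge(\dlog t)^N\big)\geq v(g).\qedhere$$
\end{proof}

\section{Optimal bounds on wild coefficients}\label{s:wild}

\subsection{The upper bounds}
The first inequality of Theorem~\ref{D} is \eqref{e:wild}, applied at a closed point of the center of $E$.

For the second, the splitting assumption says that there is a $(1-p)$-form $\rho$ with
$$\dv\rho\geq(p-1)(\Delta+X_0),\qquad T_\rho(1)=1.$$
The first condition implies $\wt_E\rho\geq-(p-1)A_{X,\Delta+X_0}(E)$. It also implies that $\rho_1=\rho/t^{p-1}$ is regular. Take $b$ as in Lemma~\ref{l:frob}; note that $\ord_Eb>0$. Then
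$$T_{\rho_1}\big((t-b^p)^{p-1}\big)=1+\sum_{i=1}^{p-1}b^i\,T_{\rho_1}(t^{p-1-i})$$
is a unit along $E$. So \eqref{e:trace} gives $(p-1)\delta(E)+\wt_E\rho\leq0$, and therefore $\delta(E)\leq A_{X,\Delta+X_0}(E)$. This should be compared with the log canonicity of $F$-split foliations, a forthcoming result of Carvajal-Rojas, Ciprietti, Fakhrivaighan and Fayolle reported in \cite[\S7.3]{BP}.

The factor $1$ is optimal. Take the projection $\mathbb A^2_{t,x}\to\mathbb A^1_t$, and the valuation which is monomial in $(x,t-x^p)$ with weights $(1,l)$, where $l>p$. Then $\delta=l-p$ and $A=l-p+1$. Example~\ref{ex:sharp} below completes the proof of Theorem~\ref{D}.

\subsection{Examples}
Put $g_{n,m}=\sum_{i=1}^nw_iy_i^m$, and let $Q$ be a power of $p$. We use the following fact:
\begin{equation}\label{e:newton}
\big(\mathbb A^{2n+1},V(z^Q\pm g_{n,m})\big)\text{ is lc}\iff\frac1Q+\frac nm\geq1,
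\end{equation}
and otherwise the pair is not lc at the origin. Indeed, every partial sum of the monomials defines a smooth or empty hypersurface in the torus. So on a toric log resolution of the ideal $(z^Q,w_1y_1^m,\dots,w_ny_n^m)$, the strict transform of the hypersurface is transversal to all strata. Hence the pair is lc exactly when this monomial ideal has lc threshold at least $1$. That threshold is $1/Q+n/m$.

\begin{example}[Equality in Theorem~\ref{D}]\label{ex:sharp}
Let $n=2(p-1)$, and define $X=\mathbb A^{2n+1}\to\mathbb A^1$ by $t=z^p+g_{n,2p}$. Every geometric fiber is a translate of the hypersurface $t=0$, which is normal because its singular locus has codimension $n\geq2$. By \eqref{e:newton}, the family is locally stable, with normal and lc geometric fibers.

Let $E$ be the monomial divisor for which $z$, $y_i$ and $w_i$ have values $1$, $l$ and $0$, where $l\geq1$. In the chart $y_i=z^l\bar y_i$ we have
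$$t=z^p\Big(1+z^{p(2l-1)}\sum w_i\bar y_i^{2p}\Big).$$
So $E$ is wild, and it is not invariant, since $\partial_zt=0$. We find
$$\delta(E)=\gamma_w(E)=p(2l-1),\qquad A_{X,X_0}(E)=1+nl-p=(p-1)(2l-1).$$
This gives equality in Theorem~\ref{D}. Moreover, by \cite[\S7.3]{BP}, the discrepancy of the foliation is
$$a(E;T_{X/C})=a(E;X,X_0)-\gamma_w(E)=-2l<-1.$$
So $T_{X/C}$ is not lc.
\end{example}

\begin{example}[The exponent in Theorem~\ref{A}]\label{ex:a}
Let $q=p^a$ with $a\geq1$, and put $g=g_{2q-3,2q}$. Let $X$ be the open subset $\{1+x+g\neq0\}$ of the affine space with coordinates $x,y_i,w_i$, and set
$$t=x^q(1+x+g).$$
The generic fiber is smooth and geometrically integral. The special fiber is $q\cdot V(x)$, so $(X,\red X_0)$ is lc, and $\delta(V(x))=0$.

Let $Q\leq q$ be a power of $p$. Put $t'=t^{1/Q}$ and $1+z=t'/x^{q/Q}$, so that $x=z^Q-g$. Then $X'$ is an open subset of the affine space with coordinates $z,y_i,w_i$. By Lemma~\ref{l:smooth} we have $\Theta'=V(z^Q-g)$. By \eqref{e:newton}, this base-change is admissible at the origin if and only if $1/Q\geq3/(2q)$. So the first $a-1$ Frobenius base-changes are admissible, and the $a$-th is not.
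\end{example}

\end{document}
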